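\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\supp{\operatorname{supp}}
\def\PP{{\mathbf P}}
\def\GG{{\mathbf G}}
\def\1{{\mathbf 1}}
\newcommand{\Lf}{\mathcal L^{\operatorname{frac}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title{The Fractional Calder\'on Problem for Time-Dependent Lorentzian Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P=\Box_g+V$ be a wave operator with smooth coefficients on a globally hyperbolic spacetime which is ultrastatic at early and late times. We prove that the causal source-to-solution map of $P^s$, $0<s<1$, in an arbitrarily thin static tube determines the manifold, the metric and the potential. The proof goes through a Lorentzian form of Gel'fand's problem, which we solve on every globally hyperbolic spacetime: the Klein--Gordon evolution across a slab, for an interval of masses, determines the slab. This also gives global uniqueness for the ordinary wave equation among time-dependent metrics $g+c^2dz^2$ that are independent of one spatial variable $z$. No analyticity, curvature, convexity or smallness assumption is made.
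\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
The Lorentzian Calder\'on problem asks whether measurements of solutions to
\begin{equation}\label{eq_wave}
\Box_gu=f,
\end{equation}
made outside a region of spacetime, determine the metric $g$ inside it up to isometry. If $g=-dt^2+h$ with $h$ independent of $t$, this is equivalent to Gel'fand's inverse spectral problem. It was solved by the boundary control method \cite{BK92}, which relies on the unique continuation theorem of \cite{Tat95}; see \cite{HLOS18} for interior data on complete manifolds. The method extends to coefficients that are real analytic in time \cite{Esk17}. For smooth time dependence, the unique continuation on which it is built can fail \cite{AB95}.

Much less is known in the smooth case. Time-dependent potentials have been recovered on Minkowski space \cite{Ste89} and on known backgrounds satisfying curvature bounds \cite{AFO22}. The data determine the lens relation of light rays \cite{SY18}. The uniqueness results for the metric itself that we know of concern metrics at or near the Minkowski metric; see \cite{ORS24} and the references in \cite{Lin26}. General globally hyperbolic metrics have been recovered, up to a conformal factor, from \emph{nonlinear} wave equations \cite{KLU18}, where interacting waves create new sources inside the unknown region.

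In Riemannian signature, nonlocality has proved to be a similar resource. Following \cite{GSU20}, it was shown in \cite{FGKU21} that the local source-to-solution map of
\begin{equation}\label{eq_riem}
(-\Delta_h)^su=f
\end{equation}
determines a closed manifold. This came five years before uniqueness was announced for the local anisotropic Calder\'on problem \cite{OAI26}. There are now versions for connection Laplacians \cite{Chi22}, complete manifolds \cite{CO23}, exterior data \cite{FGK25} and additive potentials \cite{FKU26}. The strategy of \cite{FGKU21,Chi22} has three steps. Inserting integer powers of the operator into the data gives all moments of the heat kernel, and hence the heat kernel. A transmutation formula then gives a wave equation in an auxiliary variable. Finally, the boundary control method is applied to this equation.

We carry this strategy over to Lorentzian signature, replacing \eqref{eq_riem} by a causal fractional power of a wave operator. Such powers go back to Riesz \cite{Rie49}. They arise as Dirichlet-to-Neumann maps of anti-de Sitter spaces \cite{EGV17}, and \cite{EUW} uses this relation to recover boundary Taylor series of bulk metrics. In our setting the auxiliary variable is spacelike. The coefficients do not depend on it, and we show that this gives enough unique continuation for a boundary control method, however they depend on time. To our knowledge, these are the first results that recover a general smooth time-dependent metric from linear wave data.

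\subsection{Fractional wave operators and source-to-solution maps}
A \emph{spacetime} is a triple $\mathcal M=(M,g,V)$ of the following kind. The manifold is $M=\RR_t\times N$, where $N$ is connected, without boundary, and of dimension $n\geq1$. The metric $g$ is smooth of signature $(-,+,\dots,+)$, every level set of $t$ is a spacelike Cauchy hypersurface, and $t$ increases towards the future. The potential $V$ is smooth and real. By \cite{BS05}, every connected globally hyperbolic manifold can be written in this form. We set
\[
P:=\Box_g+V,\qquad \Box_g:=-\operatorname{div}_g\operatorname{grad}_g .
\]
Fixing $T>0$, we divide $M$ into two ends and a slab,
\[
M^\pm:=\{\pm t>T\},\qquad \Omega:=\{|t|\leq T\},\qquad \Sigma^\pm:=\{t=\pm T\}.
\]

\begin{definition}
A spacetime has \emph{static ends} if there are complete Riemannian metrics $h^\pm$ on $N$ and a constant $\kappa\geq0$ such that $g=-dt^2+h^\pm$ and $V=\kappa$ on $M^\pm$.
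\end{definition}

For $\lambda\in\CC$, let $G_\lambda$ be the retarded Green operator of $P+\lambda$. Thus, for $f\in C_0^\infty(M)$, the function $u=G_\lambda f$ is the solution of $(P+\lambda)u=f$ that vanishes for $t\ll0$. We use these operators in Balakrishnan's formula \cite{Bal60}.

\begin{definition}
For $0<s<1$ and $f\in C_0^\infty(M)$, set
\begin{equation}\label{eq_def}
P^{-s}f:=\frac{\sin\pi s}{\pi}\int_0^\infty\lambda^{-s}G_\lambda f\,d\lambda .
\end{equation}
The \emph{fractional source-to-solution map} of an open set $U\subset M$ is
\[
\Lf_{P,U}:C_0^\infty(U)\to C^\infty(U),\qquad f\mapsto P^{-s}f|_U .
\]
\end{definition}

The integral converges in $C^\infty(M)$ by Lemma \ref{lem_mass} below. If $P=\partial_t^2-\Delta_h+\kappa$, the Laplace transform in time turns \eqref{eq_def} into $(\sigma^2-\Delta_h+\kappa)^{-s}$. In particular, for the Minkowski wave operator it is the hyperbolic Riesz potential.

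An \emph{isomorphism} $\psi:\mathcal M_1\to\mathcal M_2$ is a diffeomorphism that preserves time orientation and satisfies $g_1=\psi^*g_2$ and $V_1=V_2\circ\psi$. It need not preserve $t$. Isomorphisms intertwine the Green operators and the fractional powers, so the data can determine a spacetime only up to isomorphism.

\subsection{Main results and outline}
Our first theorem says that there is no other obstruction.

\begin{thm}\label{thm_frac}
Let $\mathcal M_1,\mathcal M_2$ be spacetimes with $n\geq2$ and with static ends, for the same $T$ and $\kappa$. Let $\omega$ be a nonempty connected open subset of both $N_1$ and $N_2$. Assume one of the following:
\begin{enumerate}[(i)]
\item $U=\RR\times\omega$, and on $U$ we have $V_1=V_2=\kappa$ and $g_1=g_2=-dt^2+h$ with $h$ independent of $t$;
\item $U=\{|t|>T\}\times\omega$, $\kappa>0$, and $g_1=g_2$ on $U$.
\end{enumerate}
If $\Lf_{P_1,U}=\Lf_{P_2,U}$ for one $s\in(0,1)$, then there is an isomorphism $\psi:\mathcal M_1\to\mathcal M_2$ which is the identity on $U$.
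\end{thm}

The manifolds $N_i$ and the ends are unknown outside $\omega$. Case (i) covers $\Box_g^s$ for compactly supported perturbations of Minkowski space of any size. In case (ii) nothing is known or measured in the slab.

Theorem \ref{thm_frac} will be deduced from a result in which the ends are arbitrary. We say that $\mathcal M_1,\mathcal M_2$ have \emph{common ends} if we are given isometries $\overline{M_1^\pm}\to\overline{M_2^\pm}$ of manifolds with boundary that preserve the potentials and the time orientation. We use them to identify the ends.

\begin{thm}\label{thm_mass}
Let $\mathcal M_1,\mathcal M_2$ be spacetimes with common ends. Suppose that
\begin{equation}\label{eq_data}
G_{1,\lambda}f=G_{2,\lambda}f\ \text{ on }M^+\quad\text{for all }f\in C_0^\infty(M^-),
\end{equation}
for all $\lambda$ in a set with an accumulation point in $\CC$. Then there is an isomorphism $\psi:\mathcal M_1\to\mathcal M_2$ which is the identity on both ends.
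\end{thm}

This is Gel'fand's problem in Lorentzian signature, with the squared mass as spectral parameter. It has the following consequence for the single equation \eqref{eq_wave}. The timelike symmetry of \cite{BK92} is replaced by a spacelike one.

\begin{thm}\label{thm_wave}
Let $(M_i,g_i,0)$, $i=1,2$, be spacetimes, let $0<c_i\in C^\infty(M_i)$, and put $\mathbf g_i:=g_i+c_i^2dz^2$ on $M_i\times\RR$. Let $u_i^F$ be the retarded solution of $\Box_{\mathbf g_i}u=F$. Assume one of the following:
\begin{enumerate}[(a)]
\item The spacetimes have common ends, $c_1=c_2$ there, and $u_1^F=u_2^F$ on $M^+\times\RR$ for all $F\in C_0^\infty(M^-\times\RR)$.
\item The spacetimes have static ends, $c_i=1$ there, and $n\geq2$. With $\omega$ as above and $U=\{|t|>T\}\times\omega$, we have $g_1=g_2$ on $U$, and $u_1^F=u_2^F$ on $U\times\RR$ for all $F\in C_0^\infty(U\times\RR)$.
\end{enumerate}
Then $g_1=\psi^*g_2$ and $c_1=c_2\circ\psi$ for a diffeomorphism $\psi:M_1\to M_2$. It is the identity on the ends in case (a), and on $U$ in case (b).
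\end{thm}

We do not settle the problem for \eqref{eq_wave} without any symmetry, nor do we treat measurements in a tube when the ends are not static. Note that one value of $\lambda$ cannot always suffice in Theorem \ref{thm_mass}, because $\Box_gu=0$ is conformally invariant when $n=1$.

In Section \ref{sec_red} we adapt the moment argument of \cite{FGKU21} and \cite[Section 2]{Chi22} to recover $G_\lambda$ on $U$ for every $\lambda$. There is no Gaussian bound to draw on, and the required decay comes from cutting off high temporal frequencies. Section \ref{sec_prop} contains the main new step, Proposition \ref{prop_support}: the functions $G_\lambda f$, observed near a point, determine the largest proper time from $\supp f$ to that point. In Section \ref{sec_proof} we use this to run a boundary control argument in $L^2$ of spacetime, with time separation in place of distance.

\section{Transformation into a Klein--Gordon inverse problem}\label{sec_red}

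\subsection{Green operators and a transmutation formula}
We use the following facts about globally hyperbolic manifolds \cite{BEE96}. Write $J^\pm$ and $I^\pm$ for causal and chronological futures and pasts. The \emph{time separation} $\tau(x,y)$ is the supremum of the lengths of future directed causal curves from $x$ to $y$, and is zero if there are none. It is finite and continuous, and it is positive exactly when $y\in I^+(x)$. If $x'\in J^+(x)\cap J^-(y)$, then
\[
\tau(x,y)\geq\tau(x,x')+\tau(x',y).
\]
Causally related points are joined by a maximizing curve, and every maximizing curve is an unbroken geodesic up to parametrization. For compact sets $K,K'$, the sets $J^+(K)\cap J^-(K')$ and $J^\pm(K)\cap\{a\leq t\leq b\}$ are compact.

A closed set $S$ is \emph{past compact} if $S\cap J^-(K)$ is compact for all compact $K$. In that case $J^+(S)$ is closed and past compact, and
\[
\tau_S(y):=\max_{x\in S}\tau(x,y),\qquad\tau_\varnothing:=0,
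\]
is well defined and locally bounded. Closed subsets of $\Omega$ are past compact.

By \cite{Bar15}, $P+\lambda$ is a bijection on the distributions with past compact support. Its inverse $G_\lambda$ satisfies $\supp G_\lambda f\subset J^+(\supp f)$ and is continuous from $C_0^\infty$ to $C^\infty$. For real $\lambda$, the adjoint $G_\lambda^*$ is the advanced Green operator. By the energy estimate, $G_\lambda f\in H^1_{loc}$ if $f\in L^2_{loc}$; see \cite{BW15}.

The product $(M\times\RR,\,g+dz^2)$ is again globally hyperbolic. Hence the same facts apply to
\[
\PP:=P-\partial_z^2
\]
and its retarded Green operator $\GG$. The next lemma takes the place of the Kannai formula used in \cite{FGKU21,Chi22}.

\begin{lem}\label{lem_trans}
Let $f\in\mathcal D'(M)$ have past compact support $S$, and set $W^f:=\GG(f\otimes\delta_0)$. Then $W^f$ is even in $z$,
\begin{equation}\label{eq_speed}
\supp W^f\subset\{(y,z):y\in J^+(S),\ |z|\leq\tau_S(y)\},
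\end{equation}
and, in the sense of distributions,
\begin{equation}\label{eq_trans}
G_{m^2}f=\int_\RR e^{-imz}\,W^f(\cdot,z)\,dz,\qquad m\in\CC .
\end{equation}
In particular, $G_\lambda f$ is entire in $\lambda$. For any open $O\subset M$, the family $(G_\lambda f|_O)_{\lambda\geq0}$ determines $W^f|_{O\times\RR}$.
\end{lem}
\begin{proof}
Evenness follows from uniqueness. Along a causal curve in $M\times\RR$, the change in $z$ is at most the length of the projection to $M$, and this gives \eqref{eq_speed}. Hence the right side of \eqref{eq_trans} is well defined, even and entire in $m$. It is supported in $J^+(S)$ and solves $(P+m^2)u=f$, so it equals $G_{m^2}f$. The last claim is Fourier inversion.
\end{proof}

\begin{lem}\label{lem_mass}
For $f\in C_0^\infty(M)$, the map $[0,\infty)\ni\lambda\mapsto G_\lambda f\in C^\infty(M)$ is continuous. As $\lambda\to\infty$ it is $O(\lambda^{-1})$ in $C^\infty(M)$, and it is $O(\lambda^{-k})$ in $C^\infty(M\setminus\supp f)$ for every $k$.
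\end{lem}
\begin{proof}
Let $K:=\supp f$, let $O\Subset M$ be open, and take $\chi\in C_0^\infty(\RR)$ equal to one on a sufficiently large interval centered at $0$. For smooth $F$ supported in $K$, uniqueness gives $\GG(F\otimes\cos mz)=G_{m^2}F\otimes\cos mz$. By finite speed of propagation,
\[
G_{m^2}F=\GG(F\otimes\chi\cos mz)|_{z=0}\quad\text{on }O .
\]
The continuity of $\GG$ now gives continuity in $\lambda$. It also gives, for each $j$, a bound
\[
\|G_\lambda F\|_{C^j(O)}\leq C(1+\lambda)^{j'}\|F\|_{C^{j'}},\qquad\lambda\geq0,
\]
with $C$ and $j'$ independent of $F$. Iterating $G_\lambda Pf=f-\lambda G_\lambda f$, we find
\begin{equation}\label{eq_iter}
G_\lambda f=\sum_{l=0}^{k-1}(-1)^l\lambda^{-l-1}P^lf+(-\lambda)^{-k}G_\lambda P^kf .
\end{equation}
Both decay statements follow by taking $F=P^kf$ with $k$ large.
\end{proof}

On static ends we need bounds that are global in time. We also use the following classical fact.
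\begin{equation}\label{eq_gap}
\parbox{0.82\textwidth}{A bounded continuous function on $\RR$ which vanishes on a half-line, and whose Fourier transform vanishes on a nonempty open interval, is zero.}
\end{equation}
Indeed, its Fourier transform is the distributional boundary value of a function holomorphic in a half-plane.

\begin{lem}\label{lem_static}
Let $(N,h)$ be complete and connected, let $K,K'\subset N$ be compact, and let $\mu\geq0$. Suppose that $(\partial_t^2-\Delta_h+\mu)u=0$ on $\RR\times N$, with smooth Cauchy data $(u_0,u_1)$ at $t=t_0$ supported in $K$.
\begin{enumerate}[(a)]
\item There are $C,j$, independent of $u$ and $\mu$, such that on $\RR\times K'$
\[
|u|\leq C\big(1+\min\{|t-t_0|,\mu^{-1/2}\}\big)\|(u_0,u_1)\|_{C^j}.
\]
\item For each $p\in N$, the Fourier transform of $u(\cdot,p)$ vanishes on $(-\sqrt\mu,\sqrt\mu)$.
\item If $\mu>0$ and $u=0$ on $I\times\omega$ for a half-line $I$ and a nonempty open set $\omega$, then $u=0$.
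\end{enumerate}
\end{lem}
\begin{proof}
With $L:=(-\Delta_h+\mu)^{1/2}\geq\sqrt\mu$, we have
\[
u(t)=\cos((t-t_0)L)u_0+\frac{\sin((t-t_0)L)}{L}u_1 .
\]
This formula commutes with powers of $\Delta_h$. The spectral theorem and local elliptic estimates therefore give (a) and (b). In (c), these two parts and \eqref{eq_gap} show that $u=0$ on $\RR\times\omega$. By Tataru's theorem \cite{Tat95}, a solution which vanishes on $(-R,R)\times\omega$ vanishes where $|t|+d_h(p,\omega)<R$. Let $R\to\infty$.
\end{proof}

\subsection{Local identification of the Green operators}
In the Riemannian argument, Gaussian decay of the heat kernel makes a moment problem determinate. By contrast, the kernel of $G_\lambda$ oscillates in $\lambda$ at timelike separation and has no exponential decay. Such decay is restored on bounded ranges of temporal frequency.

\begin{lem}\label{lem_moment}
Let $(\omega,h)$ be a Riemannian manifold, let $\kappa\geq0$, and let $[0,\infty)\ni\lambda\mapsto D_\lambda\in C^\infty(\RR\times\omega)$ be continuous. Suppose that:
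\begin{enumerate}
\item $(\partial_t^2-\Delta_h+\kappa+\lambda)D_\lambda=0$;
\item for each compact $K\subset\omega$ and each $k$ there is $C$ such that, on $\RR\times K$, we have $|D_\lambda|\leq C(1+|t|)$ for $\lambda\leq1$ and $|D_\lambda|\leq C\lambda^{-k}$ for $\lambda\geq1$;
\item $\int_0^\infty\lambda^{-s}D_\lambda\,d\lambda=0$ on $\RR\times\omega$.
\end{enumerate}
Then $D_\lambda=0$ for all $\lambda\geq0$.
\end{lem}
\begin{proof}
We may assume that $D_\lambda$ is real. Let $\eta$ be a real Schwartz function with $\supp\widehat\eta\subset[-B,B]$, and let $E_\lambda:=\eta*_tD_\lambda$. This function satisfies (1), and all its $t$-derivatives are continuous, so it is smooth by elliptic regularity in $\omega$. Apply $(\partial_t^2-\Delta_h+\kappa)^k$ to (3) in the sense of distributions, and then convolve with $\eta$. The result is
\begin{equation}\label{eq_moments}
\int_0^\infty\lambda^{k-s}E_\lambda\,d\lambda=0,\qquad k=0,1,2,\dots
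\end{equation}

Fix $p_0\in\omega$, a coordinate ball $\omega'\Subset\omega$ around it, and $\varrho\in C_0^\infty(\omega';\RR)$ with $\varrho(p_0)=1$. Set $\beta:=e^{-c\sqrt\lambda\,\varrho}$. If $c>0$ is small, then for all $\lambda\geq1$
\[
(-\Delta_h+\kappa+\lambda)\beta\geq\tfrac\lambda2\beta\ \text{ in }\omega',\qquad\beta=1\ \text{ on }\partial\omega' .
\]
Let $A_0$ and $A$ be the suprema over $\RR\times\omega'$ of $|E_\lambda|$ and $|E_\lambda|/\beta$. Both are finite, and $A_0$ is bounded uniformly in $\lambda\geq1$. Bernstein's inequality for the band-limited functions $E_\lambda(\cdot,p)$ gives
\[
|(-\Delta_h+\kappa+\lambda)E_\lambda|=|\partial_t^2E_\lambda|\leq B^2A\beta .
\]
The maximum principle in $\omega'$, applied for each $t$, yields $|E_\lambda|\leq(A_0+2B^2A/\lambda)\beta$. Thus $A\leq2A_0$ once $\lambda\geq\max\{1,4B^2\}$, and so
\[
|E_\lambda(t,p_0)|\leq Ce^{-c\sqrt\lambda}\quad\text{for }\lambda\geq1 .
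\]

For fixed $t$, the even function $\varphi(m):=|m|^{1-2s}E_{m^2}(t,p_0)$ is therefore integrable and exponentially decaying. Its Fourier transform is holomorphic in a strip around $\RR$. The odd moments of $\varphi$ vanish by symmetry, and the even ones vanish by \eqref{eq_moments}. Hence $\varphi=0$. Since $t$, $p_0$ and $\eta$ were arbitrary, $D_\lambda=0$.
\end{proof}

From now on we write $U^\pm:=\{\pm t>T\}\times\omega$. For a spacetime with static ends, we call $(\RR\times N,-dt^2+h^\pm,\kappa)$ its \emph{static models}. If the source and the point of observation lie in the same end, then $G_\lambda$ agrees with the Green operator of the corresponding model, by uniqueness. The models are invariant under time translation. Consequently, the restriction of $G_\lambda$ or $P^{-s}$ to $U^\pm$ determines the same operator for the model on all of $\RR\times\omega$, and conversely.

\begin{prop}\label{prop_red}
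Under the assumptions of Theorem \ref{thm_frac},
\begin{equation}\label{eq_green}
G_{1,\lambda}f=G_{2,\lambda}f\ \text{ on }U\quad\text{for all }f\in C_0^\infty(U),\ \lambda\geq0 .
\end{equation}
\end{prop}
\begin{proof}
In case (i), we apply Lemma \ref{lem_moment} to $D_\lambda:=(G_{1,\lambda}f-G_{2,\lambda}f)|_U$. Only condition (2) needs checking. Since $P_1^lf=P_2^lf$ for all $l$, the sums in \eqref{eq_iter} cancel, and
\[
D_\lambda=(-\lambda)^{-k}(G_{1,\lambda}-G_{2,\lambda})P_1^kf\quad\text{on }U .
\]
With Lemma \ref{lem_mass}, this gives (2) on bounded time intervals. For $t\ll0$ we have $D_\lambda=0$. Finally, choose $t_0>T$ later than $\supp f$. The Cauchy data of $G_{i,\lambda}f$ at $t_0$ are supported in a fixed compact set, and they decrease rapidly in $\lambda$ by Lemma \ref{lem_mass}. Lemma \ref{lem_static}(a) then gives (2) for $t\geq t_0$.

In case (ii), we first apply case (i) to the static models. This proves \eqref{eq_green} when the source and the observation are in the same end. Sources in $U^+$ have no effect on $U^-$, so it remains to consider $f\in C_0^\infty(U^-)$ observed on $U^+$. Extend $G_{i,\lambda}f|_{M_i^+}$ to a solution $v_{i,\lambda}$ of the homogeneous equation on the whole future static model, and put
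\[
D_\lambda:=v_{1,\lambda}-v_{2,\lambda}\quad\text{on }\RR\times\omega .
\]
Since $\kappa>0$, Lemmas \ref{lem_mass} and \ref{lem_static}(a) give $|D_\lambda|\leq C_k(1+\lambda)^{-k}$ for every $k$, uniformly in $t$ and locally uniformly in $\omega$. Thus $\int_0^\infty\lambda^{-s}D_\lambda\,d\lambda$ is bounded in $t$. By Lemma \ref{lem_static}(b), its Fourier transform in $t$ vanishes on $(-\sqrt\kappa,\sqrt\kappa)$. The integral vanishes for $t>T$ by assumption, and hence for all $t$ by \eqref{eq_gap}. Lemma \ref{lem_moment} gives $D_\lambda=0$.
\end{proof}

\section{Wave propagation and time separation}\label{sec_prop}

The results of this section hold on every spacetime. As $P$ has real coefficients, we now take all functions to be real valued.

\subsection{Unique continuation and a support theorem}
We use the following case of the theorem of Tataru \cite{Tat95}, H\"ormander \cite{Hor97} and Robbiano--Zuily \cite{RZ98}.

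\begin{prop}\label{prop_uc}
(Unique continuation) Let $H$ be smooth near $x_*\in M$, with
\[
-1<g^{-1}(dH,dH)<0\quad\text{at }x_* .
\]
Let $w$ be an $H^1$ solution of $\PP w=0$ near $X_*:=(x_*,H(x_*))$ which vanishes where $z>H(x)$. Then $w$ vanishes in a neighborhood of $X_*$.
\end{prop}
\begin{proof}
The coefficients of $\PP$ are smooth and independent of $z$, and its principal symbol $p=g^{-1}(\xi,\xi)+\zeta^2$ is real. For such operators, the cited theorem gives unique continuation from $\{\phi>0\}$ across $\{\phi=0\}$ provided that this surface is strongly pseudoconvex in $\{\zeta=0\}$. This is a sign condition on Poisson brackets. It is imposed only at those nonzero covectors
\[
\Xi=(\xi,0)+i\gamma\,d\phi,\qquad\xi\in T^*_{x_*}M,\quad\gamma\geq0,
\]
for which $p(\Xi)=\{p,\phi\}(\Xi)=0$. We check that there are none for $\phi=z-H(x)$.

If $\gamma=0$, then $\xi$ would be a nonzero null covector orthogonal to the timelike covector $dH$, which is impossible. If $\gamma>0$, then $i\gamma$ would be a double root of the real polynomial $r\mapsto p((\xi,0)+r\,d\phi)$. This is also impossible, because the polynomial is quadratic with leading coefficient $p(d\phi)=1+g^{-1}(dH,dH)>0$.
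\end{proof}

For $f$ with past compact support, define the height of the wave $W^f$ over $y\in M$ by
\[
b_f(y):=\inf\{a\in\RR:\ W^f=0\text{ on }O\times(a,\infty)\text{ for some neighborhood $O$ of }y\}.
\]
This is an upper semicontinuous function with values in $[-\infty,\infty)$. By Lemma \ref{lem_trans}, the number $b_f(y)$ is determined by the restrictions of $G_\lambda f$, $\lambda\geq0$, to any one neighborhood of $y$. We now show that the bound \eqref{eq_speed} is always attained.

\begin{prop}\label{prop_support}
(Support theorem) Let $f\in L^2_{loc}(M)$ have past compact support $S$. Then
\[
\tau_S(y)=\max\{b_f(y),0\}\quad\text{for every }y\in M .
\]
\end{prop}
\begin{proof}
Write $b=b_f$ and $W=W^f$. By \eqref{eq_speed}, we have $b\leq\tau_S$ everywhere and $b=-\infty$ outside $J^+(S)$. It therefore suffices to derive a contradiction from
\[
\ell:=\tau_S(y)>0,\qquad b(y)<\ell .
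\]

\emph{Step 1: regularization.} Let $w:=\GG(f\otimes\1_{(-1,0)})$. Then $w\in H^1_{loc}$, and $\PP w=0$ for $z>0$. By translation invariance,
\[
w(\cdot,z)=\int_z^{z+1}W(\cdot,z')\,dz',\qquad\partial_zw(\cdot,z)=W(\cdot,z+1)-W(\cdot,z).
\]
Locally on $M$, the distribution $W$ vanishes for large $z$. Hence $w$ vanishes on a set $O\times(a,\infty)$ if and only if $W$ does. It follows that $w=0$ on $\{z>b(x)\}$, and that
\begin{equation}\label{eq_top}
(x,b(x))\in\supp w\quad\text{whenever }b(x)>-\infty .
\end{equation}

\emph{Step 2: a bound on the past light cone of $y$.} Put
\[
Q:=J^+(S)\cap J^-(y),\qquad\rho:=\ell-\tau(\cdot,y).
\]
The set $Q$ is compact, and $0\leq\rho\leq\ell$ on $Q$ by the reverse triangle inequality. Let $x\in Q\setminus\{y\}$ satisfy $\rho(x)=\ell$, so that $x$ is joined to $y$ by a null geodesic. We claim that $\tau_S(x)<\ell$. Otherwise a timelike geodesic from $S$ to $x$ of length at least $\ell$, followed by this null geodesic, would be a maximizing curve that is not a geodesic.

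Together with $b(y)<\ell$, this shows that $b<\ell$ on the compact set $Q\cap\{\rho=\ell\}$. By upper semicontinuity, there is $\delta\in(0,\ell)$ with
\begin{equation}\label{eq_cone}
b\leq\ell-\delta\quad\text{on }Q\cap\{\rho=\ell\}.
\end{equation}

\emph{Step 3: $b\leq0$ on the open set $O:=\{\rho<\delta\}$.} Suppose that $x_1\in O$ and $b(x_1)>0$. Then $x_1\in Q$. Since $\ell-\rho(x_1)>\ell-\delta$, there is $F\in C^\infty(\RR)$ with
\[
0<F'<1,\qquad F(0)>0,\qquad F(\rho(x_1))<b(x_1),\qquad F(\ell)>\ell-\delta .
\]
Indeed, take $F(0)$ small, $F'$ small up to $\rho(x_1)$, and $F'$ close to one from shortly afterwards. The upper semicontinuous function $b-F\circ\rho$ attains a maximum $c>0$ over $Q$ at some point $x_*$. There $b(x_*)>F(\rho(x_*))>0$, and \eqref{eq_cone} forces $\rho(x_*)<\ell$. Thus $x_*\in I^-(y)$. Since $b=-\infty$ on $I^-(y)\setminus Q$, we obtain
\[
b\leq F\circ\rho+c\quad\text{near $x_*$, with equality at }x_* .
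\]

The function $\rho$ need not be smooth, so we replace it by a support function. This is Calabi's device, used in Lorentzian geometry in \cite{Esc88}. Choose a point $q\neq x_*$ on a maximizing geodesic from $x_*$ to $y$, so close to $x_*$ that the segment between them lies in a convex normal neighborhood. For $x$ near $x_*$, let $\sigma(x)$ be the length of the timelike geodesic from $x$ to $q$ in that neighborhood. Then $\sigma$ is smooth, and $g^{-1}(d\sigma,d\sigma)=-1$ by the Gauss lemma. Moreover, $\tau(x,y)\geq\sigma(x)+\tau(q,y)$, with equality at $x_*$. As $F$ is increasing, the smooth function
\[
H:=F\big(\ell-\sigma-\tau(q,y)\big)+c
\]
satisfies $b\leq H$ near $x_*$ and $H(x_*)=b(x_*)>0$. Also $g^{-1}(dH,dH)=-(F')^2\in(-1,0)$. By Proposition \ref{prop_uc}, $w$ vanishes near $(x_*,b(x_*))$. This contradicts \eqref{eq_top}.

\emph{Step 4: $f=0$ on $O$.} By Step 3 and evenness, $W|_{O\times\RR}$ is supported in $\{z=0\}$. Locally it is a finite sum $\sum_{j=0}^Ja_j\otimes\delta_0^{(j)}$. The coefficient of $\delta_0^{(J+2)}$ in the equation $\PP W=f\otimes\delta_0$ shows that $a_J=0$. By descending induction $W=0$ over $O$, and so $f=0$ on $O$. But $O$ contains a point $x_0\in S$, namely one with $\tau(x_0,y)=\ell$. This is the desired contradiction.
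\end{proof}

\subsection{Approximate controllability and inner products}
We shall control the slab by advanced waves with sources in $M^+$. Elements of $L^2(\Omega)=L^2(\Omega,dV_g)$ are extended by zero to $M$. For $\phi\in C_0^\infty(M^+)$, the restriction of $G_\lambda^*\phi$ to $\Omega$ is smooth, has compact support, and solves $(P+\lambda)u=0$.

\begin{lem}\label{lem_dense}
(Approximate controllability) The functions $G_\lambda^*\phi|_\Omega$, with $\phi\in C_0^\infty(M^+)$ and $\lambda\geq0$, span a dense subspace of $L^2(\Omega)$.
\end{lem}
\begin{proof}
If $f\in L^2(\Omega)$ is orthogonal to all of them, then $G_\lambda f=0$ on $M^+$ for every $\lambda\geq0$. By Proposition \ref{prop_support}, $\tau_{\supp f}=0$ on $M^+$. The chronological future of every point of $\Omega$ meets $M^+$, so $\supp f$ is empty.
\end{proof}

\begin{lem}\label{lem_jets}
For fixed $\lambda\geq0$, the functions $G_\lambda^*\phi$ with $\phi\in C_0^\infty(M^+)$ realize all smooth compactly supported Cauchy data on any level set of $t$ in $\Omega$. As $\lambda$ also varies, their $2$-jets at any $x\in\Omega$ span the space of all $2$-jets.
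\end{lem}
\begin{proof}
Let $u$ solve $(P+\lambda)u=0$ on $M$ with the given data. Take a smooth $\theta(t)$ equal to one for $t\leq T+1$ and to zero for $t\geq T+2$. Then $\phi:=(P+\lambda)(\theta u)\in C_0^\infty(M^+)$ and $G^*_\lambda\phi=\theta u$, which proves the first claim. The $2$-jets obtained at $x$ therefore fill the hyperplane $(P+\lambda)u(x)=0$. Different values of $\lambda$ give different hyperplanes.
\end{proof}

The role of the Blagovestchenskii identity is played by the Lagrange identity, as in one-dimensional inverse spectral theory. Although $g$ is indefinite, the inner product it computes is positive definite.

\begin{lem}\label{lem_blag}
(Inner products) Under the assumptions of Theorem \ref{thm_mass}, let $u_i:=G^*_{i,\lambda}\phi$ and $v_i:=G^*_{i,\mu}\phi'$, where $\phi,\phi'\in C_0^\infty(M^+)$ and $\lambda,\mu\geq0$. Then $u_1=u_2$ on both ends, and
\[
(u_1,v_1)_{L^2(\Omega_1)}=(u_2,v_2)_{L^2(\Omega_2)} .
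\]
\end{lem}
\begin{proof}
By analyticity, \eqref{eq_data} holds for all $\lambda$. Taking adjoints gives $u_1=u_2$ on $M^-$. On $M^+$ the same holds by uniqueness of advanced solutions. The argument applies equally to $v_i$. By Green's formula,
\[
(\lambda-\mu)(u_i,v_i)_{L^2(\Omega_i)}=\int_{\Omega_i}(u_iP_iv_i-v_iP_iu_i)\,dV_{g_i}
\]
depends only on the Cauchy data of $u_i,v_i$ and the induced metric on $\Sigma^\pm$. It is thus independent of $i$. This proves the identity for $\lambda\neq\mu$. The case $\lambda=\mu$ follows by continuity, using Lemma \ref{lem_mass} with time reversed.
\end{proof}

Finally, points are distinguished by their time separations from the future end. Such functions were used for analytic spacetimes in \cite{LOY16}.

\begin{lem}\label{lem_sep}
If $x,x'\in\Omega$ and $\tau(x,y)=\tau(x',y)$ for all $y\in M^+$, then $x=x'$.
\end{lem}
\begin{proof}
Choose $y\in M^+$ with $\ell:=\tau(x,y)>0$, and a past directed unit speed maximizing geodesic $\gamma:[0,\ell]\to M$ from $y$ to $x$. For small $\varepsilon>0$ we have $\gamma(\varepsilon)\in M^+$, so $\tau(x',\gamma(\varepsilon))=\ell-\varepsilon$. Follow $\gamma|_{[0,\varepsilon]}$ and then a maximizing geodesic from $\gamma(\varepsilon)$ to $x'$. This curve has length $\ell=\tau(x',y)$, so it is an unbroken geodesic. Hence $x'=\gamma(\ell)=x$.
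\end{proof}

\section{Proofs of the Theorems}\label{sec_proof}

In the first two subsections we work under the assumptions of Theorem \ref{thm_mass}.

\subsection{Recovery of the manifold}
Let $\mathcal S$ be the linear span of the pairs
\[
\big(G^*_{1,\lambda}\phi|_{\Omega_1},\ G^*_{2,\lambda}\phi|_{\Omega_2}\big),\qquad\phi\in C_0^\infty(M^+),\quad\lambda\geq0 .
\]
By Lemmas \ref{lem_dense} and \ref{lem_blag}, there is a unique unitary operator
\[
\Theta:L^2(\Omega_1)\to L^2(\Omega_2)\quad\text{with}\quad\Theta u_1=u_2\ \text{ for all }(u_1,u_2)\in\mathcal S .
\]
We show that $\Theta$ intertwines multiplication by time separation functions. This parallels the use of eikonal operators in the algebraic form of the boundary control method \cite{BD14}. For $y\in M^+$ and $r\geq0$, put
\[
A_i(y,r):=\{x\in\Omega_i:\tau_i(x,y)\leq r\}.
\]
We write $\1_A$ both for an indicator function and for the operator of multiplication by it.

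\begin{lem}\label{lem_proj}
For all $y\in M^+$ and $r\geq0$, we have $\Theta\1_{A_1(y,r)}=\1_{A_2(y,r)}\Theta$.
\end{lem}
\begin{proof}
For $f\in L^2(\Omega_1)$, $\phi\in C_0^\infty(M^+)$ and $\lambda\geq0$, unitarity gives
\[
(G_{2,\lambda}\Theta f,\phi)=(\Theta f,G^*_{2,\lambda}\phi)_{L^2(\Omega_2)}=(f,G^*_{1,\lambda}\phi)_{L^2(\Omega_1)}=(G_{1,\lambda}f,\phi).
\]
Hence $b_{\Theta f}=b_f$ on $M^+$, by Lemma \ref{lem_trans}. By Proposition \ref{prop_support}, $f$ is supported in the closed set $A_1(y,r)$ if and only if $\Theta f$ is supported in $A_2(y,r)$. So $\Theta$ maps $L^2(A_1(y,r))$ onto $L^2(A_2(y,r))$. Being unitary, it intertwines the orthogonal projections onto these spaces.
\end{proof}

\begin{prop}\label{prop_homeo}
There is a homeomorphism $\psi:\Omega_1\to\Omega_2$ such that
\begin{equation}\label{eq_psi}
\tau_2(\psi(x),y)=\tau_1(x,y)\quad\text{for all }x\in\Omega_1,\ y\in M^+ .
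\end{equation}
It is the identity on $\Sigma^+$, and $\Theta\1_A=\1_{\psi(A)}\Theta$ for every Borel set $A\subset\Omega_1$.
\end{prop}
\begin{proof}
Given $x\in\Omega_1$, choose nonzero $f_j\in L^2(\Omega_1)$ whose supports shrink to $x$, and points $x_j'\in\supp\Theta f_j$. Fix $y\in M^+$. If $r>\tau_1(x,y)$, then $\1_{A_1(y,r)}f_j=f_j$ for large $j$, and Lemma \ref{lem_proj} gives $\tau_2(x_j',y)\leq r$. If $0\leq r<\tau_1(x,y)$, then $\1_{A_1(y,r)}f_j=0$ for large $j$, and the lemma gives $\tau_2(x_j',y)\geq r$. Therefore
\[
\tau_2(x_j',y)\to\tau_1(x,y)\quad\text{for every }y\in M^+ .
\]
Taking $y_0\in M^+\cap I^+(x)$, we see that $x_j'$ eventually lies in the compact set $J^-(y_0)\cap\Omega_2$. Any limit point $\psi(x)$ satisfies \eqref{eq_psi}, and by Lemma \ref{lem_sep} only one point does. Exchanging the two spacetimes gives an inverse of $\psi$.

If $x_j\to x$, then by \eqref{eq_psi} the points $\psi(x_j)$ eventually lie in the same compact set, and $\psi(x)$ is their only possible limit point. Thus $\psi$ is continuous, and likewise $\psi^{-1}$. Causal curves from $\Sigma^+$ to $M^+$ stay in the common end, so $\psi$ fixes $\Sigma^+$ pointwise.

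The Borel sets $A$ with $\Theta\1_A=\1_{\psi(A)}\Theta$ form a $\sigma$-algebra $\mathfrak A$. It contains each $A_1(y,r)$, by \eqref{eq_psi} and Lemma \ref{lem_proj}. If $x\neq x'$, Lemma \ref{lem_sep} shows that one of these sets, or its complement, contains a neighborhood of $x$ and misses a neighborhood of $x'$. Taking finite intersections and unions, we find for any disjoint compact sets $K,K'$ an element of $\mathfrak A$ which contains $K$ and misses $K'$. As $\Omega_1\setminus K$ is a countable union of compact sets, $K\in\mathfrak A$. Hence $\mathfrak A$ contains all Borel sets.
\end{proof}

\subsection{Recovery of the metric and potential}
To see that $\psi$ is smooth we use solutions as coordinates, an idea taken from the Poisson embedding of \cite{LLS20}.

\begin{lem}\label{lem_smooth}
The map $\psi$ is a diffeomorphism. There is a nowhere vanishing $a\in C^\infty(\Omega_1)$ such that
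\begin{equation}\label{eq_a}
v_1=a\cdot(v_2\circ\psi)\quad\text{for all }(v_1,v_2)\in\mathcal S .
\end{equation}
\end{lem}
\begin{proof}
Let $\nu(A):=\operatorname{Vol}_{g_2}(\psi(A))$, a Borel measure with full support in $\Omega_1$. Take $(u_1,u_2)$ and $(v_1,v_2)$ in $\mathcal S$, and write $\tilde u=u_2\circ\psi$, $\tilde v=v_2\circ\psi$. Proposition \ref{prop_homeo} gives $(\1_Au_1,v_1)=(\1_{\psi(A)}u_2,v_2)$ for every Borel set $A$. Thus
\[
u_1v_1\,dV_{g_1}=\tilde u\tilde v\,d\nu,\qquad u_1^2\,dV_{g_1}=\tilde u^2\,d\nu .
\]
Multiply the first identity by $u_1$ and the second by $v_1$. We obtain $u_1\tilde u\tilde v=v_1\tilde u^2$ almost everywhere for $\nu$, and hence everywhere by continuity.

Fix $x\in\Omega_1$. By Lemma \ref{lem_jets}, each of the conditions $u_1(x)=0$ and $\tilde u(x)=0$ defines a proper subspace of $\mathcal S$. Choose $(u_1,u_2)$ outside both. Near $x$ we then have
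\[
\frac{v_2}{u_2}\circ\psi=\frac{v_1}{u_1}\quad\text{for all }(v_1,v_2)\in\mathcal S .
\]
By Lemma \ref{lem_jets}, some $n+1$ of the quotients $v_2/u_2$ have independent differentials at $\psi(x)$. Hence $\psi$ is smooth near $x$, up to the boundary. By symmetry, so is its inverse. Near $x$, equation \eqref{eq_a} holds with the smooth nonvanishing function $a=u_1/\tilde u$. As \eqref{eq_a} determines $a$ at each point, these local definitions agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_mass}]
Let $\tilde P:=\Box_{\psi^*g_2}+V_2\circ\psi$ on $\Omega_1$. If $(v_1,v_2)$ is one of the pairs spanning $\mathcal S$, with parameter $\lambda$, then \eqref{eq_a} gives
\[
a^{-1}P_1(a\tilde v)=-\lambda\tilde v=\tilde P\tilde v .
\]
The $2$-jets of these functions $\tilde v$ span all $2$-jets at each point, so $a^{-1}P_1a=\tilde P$ as differential operators. Comparing second order terms gives $g_1=\psi^*g_2$. The first order terms then give $da=0$, and the remaining terms give $V_1=V_2\circ\psi$.

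On $\Sigma^+$ the map $\psi$ is the identity and $v_1=v_2$, so $a=1$. As $\psi$ preserves the boundary, it maps $\Sigma^-$ onto itself. For $x\in\Sigma^-$, Lemma \ref{lem_blag} and \eqref{eq_a} give $v_2(x)=v_1(x)=v_2(\psi(x))$. By Lemma \ref{lem_jets}, $v_2|_{\Sigma^-}$ can be any element of $C_0^\infty(\Sigma^-)$, so $\psi(x)=x$.

Extend $\psi$ by the identity on the ends. The extension is an isometry on either side of $\Sigma^\pm$, fixes $\Sigma^\pm$ pointwise, and preserves the future unit normal. In Gaussian normal coordinates about $\Sigma^\pm$ it is therefore the identity. So it is smooth, and it is the required isomorphism.
\end{proof}

\subsection{Measurements in a tube}
It remains to pass from $U^\pm$ to the whole ends. For the static models we use \cite[Theorem 2]{HLOS18}, in the following form. Let $(N_i,h_i)$ be complete connected Riemannian manifolds of dimension at least two with a common nonempty open subset $\omega$. If the source-to-solution maps of $\partial_t^2-\Delta_{h_i}$ on $(0,\infty)\times\omega$ agree, then the manifolds are isometric. The isometry constructed there matches points having the same distance functions on a nonempty open subset of $\omega$, and so it fixes that subset.

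\begin{prop}\label{prop_tube}
Let $\mathcal M_1,\mathcal M_2$ be spacetimes with $n\geq2$ and static ends, for the same $T$ and $\kappa$. Let $\omega$ be a common nonempty connected open subset of $N_1$ and $N_2$. Suppose that $g_1=g_2$ on $U:=U^-\cup U^+$ and that \eqref{eq_green} holds. Then there is an isomorphism $\mathcal M_1\to\mathcal M_2$ which is the identity on $U$.
\end{prop}
\begin{proof}
By analyticity, \eqref{eq_green} also holds for $\lambda=-\kappa$. Hence the source-to-solution maps of $\partial_t^2-\Delta_{h_i^\pm}$ agree on $\RR\times\omega$, and the result just quoted gives isometries $(N_1,h_1^\pm)\to(N_2,h_2^\pm)$. They are the identity on all of $\omega$, since local isometries that agree on an open subset of a connected manifold agree everywhere. With these identifications the spacetimes have common ends.

Let $\lambda>0$ and $f\in C_0^\infty(U^-)$. On $M^+$, the difference $G_{1,\lambda}f-G_{2,\lambda}f$ solves the static homogeneous equation, has compactly supported Cauchy data, and vanishes on $U^+$. By Lemma \ref{lem_static}(c), it vanishes on $M^+$. Taking adjoints, we get
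\[
G^*_{1,\lambda}\phi=G^*_{2,\lambda}\phi\ \text{ on }U^-\quad\text{for all }\phi\in C_0^\infty(M^+).
\]
Lemma \ref{lem_static}(c) extends this equality to $M^-$. Taking adjoints again gives \eqref{eq_data} for all $\lambda>0$, and Theorem \ref{thm_mass} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_frac}]
Propositions \ref{prop_red} and \ref{prop_tube} give an isomorphism $\psi$ which is the identity on $U^-\cup U^+$. This settles case (ii). In case (i), $\psi|_U$ and the identity are local isometries of the connected set $U$ into $M_2$ that agree on $U^+$, so they coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_wave}]
Set
\[
g_i':=c_i^{-2}g_i,\qquad\varphi_i:=c_i^{n/2},\qquad V_i:=-\varphi_i^{-1}\Box_{g_i'}\varphi_i .
\]
Conformal changes preserve spacelike Cauchy hypersurfaces, so $(M_i,g_i',V_i)$ is a spacetime. Let $P_i$, $G_{i,\lambda}$ and $\GG_i$ be its operators. Since $\mathbf g_i=c_i^2(g_i'+dz^2)$ in dimension $n+2$, we have
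\[
\Box_{\mathbf g_i}u=c_i^{-2}\varphi_i^{-1}(P_i-\partial_z^2)(\varphi_iu),\qquad\text{hence}\qquad\varphi_iu_i^F=\GG_i(c_i^2\varphi_iF).
\]
The functions $c_i$ agree where the sources and observations are located, so $\GG_1$ and $\GG_2$ agree for those sources and observations. By Lemma \ref{lem_trans}, for $\chi\in C_0^\infty(\RR)$ the Fourier transform in $z$ of $\GG_i(f\otimes\chi)$ is $\widehat\chi(m)G_{i,m^2}f$. We thus obtain, for all $\lambda\geq0$, equation \eqref{eq_data} in case (a) and equation \eqref{eq_green} in case (b).

The new spacetimes have common ends in case (a), and static ends with $\kappa=0$ in case (b). Theorem \ref{thm_mass} or Proposition \ref{prop_tube} gives $\psi$ with $g_1'=\psi^*g_2'$ and $V_1=V_2\circ\psi$. In both cases $\psi$ maps $M_1^-$ onto $M_2^-$. Finally, $\varphi_1$ and $\varphi_2\circ\psi$ both solve $P_1\varphi=0$, and they agree on $M_1^-$. By uniqueness for the Cauchy problem they are equal. Hence $c_1=c_2\circ\psi$ and $g_1=\psi^*g_2$.
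\end{proof}

\end{document}
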